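\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{trm}{Theorem}[section]
\newtheorem{prop}[trm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[trm]{Definition}
\newtheorem{rmk}[trm]{Remark}

\def\OO{\mathcal{O}}
\def\CC{\mathbb{C}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\pone{\mathbb{P}^1}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\gon}{gon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{The Hurwitz bound for Brill-Noether general curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Brill-Noether general complex curve of sufficiently large genus $g$ has at most $6(g-1)$ automorphisms, and that this bound is attained for infinitely many $g$. The extremal examples are \'etale cyclic covers of curves of genus $2$, and we establish their generality by reducing modulo the degree of the cover.
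\end{abstract}

\section{Introduction}

By a theorem of Hurwitz, a smooth complex curve of genus $g\geq 2$ has at most $84(g-1)$ automorphisms. Equality occurs for infinitely many $g$ (cf. \cite{Macbeath}), and in every genus there is a curve with at least $8g+8$ automorphisms (cf. \cite{Accola} and \cite{Maclachlan}). It is natural to ask how much symmetry remains possible if the curve has no unexpected linear series. We call a curve of genus $g$ \emph{Brill-Noether general} if it carries no $g^r_d$ with
\[ \rho(g,r,d)=g-(r+1)(g-d+r)<0. \]
The general curve has this property by \cite{GH}, and examples lying on special surfaces are given in \cite{Laz} and \cite{ABFS}.

For curves with automorphisms, the earlier results known to us concern general cyclic covers. A general \'etale double cover has maximal gonality precisely when the genus of the base is odd, see \cite{AF}. A general double cover with two branch points lies on no Brill-Noether divisor, see \cite{Bud}. A general \'etale cyclic cover carries no $g^r_d$ with $\rho<-r$, see \cite{Schwarz}. These results do not apply to the most symmetric curves, which are rigid as curves with a group action and so cannot be degenerated. Our main result determines the sharp form of the Hurwitz bound in large genus:

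\begin{trm}\label{bound}
There exists an integer $g_0$ such that every Brill-Noether general curve $C$ of genus $g\geq g_0$ satisfies
\[ |\Aut(C)|\leq 6(g-1). \]
\end{trm}

In particular, only finitely many Hurwitz curves are Brill-Noether general, and in every large genus the curves with the greatest number of automorphisms are Brill-Noether special. The Klein quartic shows that small genera must be excluded. We do not compute $g_0$.

The constant $6$ cannot be lowered:

\begin{trm}\label{sharp}
Let $\ell$ be an odd prime and $g=\ell+1$. The general \'etale cyclic cover of degree $\ell$ of a curve of genus $2$ is Brill-Noether general. If $\ell\equiv 1 \pmod 3$, there is a Brill-Noether general curve of genus $g$ on which a group $\ZZ/\ell\rtimes\ZZ/6$, of order $6(g-1)$, acts faithfully.
\end{trm}

The curves in the second statement belong to a one-dimensional family described by Izquierdo and Reyes-Carocca in \cite{IRC}. Larger groups in genus $\ell+1$ were studied by Belolipetsky and Jones in \cite{BJ}.

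To prove Theorem \ref{sharp}, we degenerate equivariantly to a curve of compact type with identical tails, as in \cite{Bud} and \cite{Schwarz}. Our curve has an elliptic spine, with the tails attached along a subgroup of order $\ell$. This configuration appears in \cite[Section 3]{Schwarz}, where the Pl\"ucker formula gives $\rho\geq -r(r+2)$. We obtain $\rho\geq 0$ by passing to characteristic $\ell$, where all the attaching points collide.

The proof of Theorem \ref{bound} has three steps. First, a non-trivial automorphism of a Brill-Noether general curve has at most $10$ fixed points. A large automorphism group therefore contains an element with small centralizer, and is almost nilpotent by results of Fong, Hartley-Meixner and Khukhro. Fong's result depends on the classification of finite simple groups. Secondly, we deduce that the curve dominates a large abelian cover of a rigid curve, and we classify the rigid curves that can occur. Lastly, we construct special linear series in each case, mostly from line bundles on abelian varieties.

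Unless stated otherwise, curves are smooth, connected and projective over $\CC$.

\section{Cyclic covers of curves of genus two}

We say that a linear series has a cusp at a point if its vanishing sequence there is at least $(0,2,3,\ldots,r+1)$. Its Wronskian then vanishes to order at least $r$ at this point.

\begin{prop}\label{cusps}
Let $\ell$ be an odd prime and let $E$ be an elliptic curve over $\overline{\QQ}$ with good reduction at a place above $\ell$. Let $T\subseteq E$ be a subgroup of order $\ell$ whose points all reduce to the origin. If $E_\CC$ carries a $g^r_d$ with $r\geq 1$ and $d\leq \ell$ having a cusp at every point of $T$, then $\rho(\ell+1,r,d)\geq 0$.
\end{prop}

\begin{proof}
Since $\rho(\ell+1,1,\ell)=\ell-3$, we may assume $(r,d)\neq(1,\ell)$. The series in question are parametrized by a variety over $\overline{\QQ}$, so one of them, say $(L,V)$, is defined over a number field. Enlarging this field and localizing at the given place, we obtain a discrete valuation ring $R$, an elliptic curve $\mathcal{E}$ over $R$ on which the points of $T$ are sections, and a line bundle $\mathcal{L}$ extending $L$. The module $V\cap H^0(\mathcal{E},\mathcal{L})$ is saturated in $H^0(\mathcal{E},\mathcal{L})$. Hence it has a basis $s_0,\ldots,s_r$ whose reductions vanish at the origin to orders
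\[ 0\leq a_0<\cdots<a_r\leq d. \]

We compute Wronskians with respect to a nowhere vanishing vector field on $\mathcal{E}$, so that $W(s_0,\ldots,s_k)$ is a section of $\mathcal{L}^{k+1}$. Every subseries of $V$ of positive dimension has a cusp at each point of $T$, so this section vanishes there to order at least $k$. Consequently its reduction is either zero or vanishes at the origin to order at least $k\ell$. On the other hand, if $a_0,\ldots,a_k$ are distinct modulo $\ell$, the reduction vanishes to order exactly $\sum_{i\leq k}(a_i-i)$, because its leading coefficient is a unit times $\prod_{i<j\leq k}(a_j-a_i)$.

Suppose that two of the $a_i$ are congruent modulo $\ell$. Then $a_0=0$ and $a_r=d=\ell$, so $r\geq 2$ and $0<a_1<\ell$. Taking $k=1$ gives $a_1-1\geq \ell$, which is absurd. We may therefore take $k=r$. A line bundle of degree $1$ on an elliptic curve has only one section, so $a_{r-1}\leq d-2$, and we get
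\[ r\ell\leq\sum_{i=0}^r(a_i-i)\leq (r+1)(d-r)-r. \]
This is the required inequality, as $\rho(\ell+1,r,d)=(r+1)(d-r)-r(\ell+1)$.
\end{proof}

\textbf{Proof of Theorem \ref{sharp}:} Take $E$ and $T$ as in Proposition \ref{cusps}. Such a subgroup exists for any $E$ with good reduction, because the reduced curve has at most $\ell$ points killed by $\ell$. At each $t\in T$ we attach a copy $E_t$ of $E$ by its origin. This gives a stable curve $Y$ of compact type and of genus $g=\ell+1$.

We claim that the general fiber of any one-parameter smoothing of $Y$ is Brill-Noether general. Otherwise, by Serre duality, it has a $g^r_d$ with $\rho<0$, $r\geq 1$ and $d\leq g-1=\ell$. By \cite{EH}, the components of $Y$ then carry series of degree $d$ and dimension $r$ whose vanishing sequences at the nodes satisfy
\[ a_i(E,t)+a_{r-i}(E_t,0)\geq d. \]
Since $a_{r-1}(E_t,0)\leq d-2$, the series on $E$ has a cusp at every point of $T$. This contradicts Proposition \ref{cusps}.

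The group $T$ acts freely on $Y$ with a quotient of genus $2$, and the cover deforms together with its base. The first statement follows, because the moduli space of such covers is irreducible.

Assume now that $\ell\equiv 1\pmod 3$. We take for $E$ the curve $y^2=x^3+1$, which has complex multiplication by $\ZZ[\omega]$, where $\omega=e^{2\pi i/3}$. Write $\ell=\pi\overline{\pi}$ in this ring and let $T=\ker(\pi)$. The endomorphism $\pi$ multiplies the invariant differential by $\pi$. Its reduction at a place above $\pi$ is therefore inseparable of degree $\ell$, and $T$ reduces to the origin. Moreover, $T$ is stable under $\mu_6\subseteq\ZZ[\omega]$.

The group $G=T\rtimes\mu_6$ acts on $Y$ as follows: the element $z\mapsto uz+s$ acts in this way on the spine, and sends $v\in E_t$ to $u^{-1}v\in E_{ut+s}$. The nodes form one orbit, and the stabilizer of a node acts on the two tangent lines by inverse characters. Hence there is a $G$-invariant first order deformation smoothing all the nodes. The fixed locus of $G$ in the versal deformation space of $Y$ is smooth, so $Y$ has a $G$-equivariant smoothing. Its general fiber is the required curve. \hfill $\square$

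\section{Special linear series on covers}

A Brill-Noether general curve of genus $g$ satisfies $2\gon(C)\geq g+2$, while every curve of genus $h$ has gonality at most $\lfloor (h+3)/2\rfloor$. We first use this to bound numbers of fixed points.

\begin{prop}\label{fixed}
Let $C$ be a Brill-Noether general curve of genus $g\geq 22$ and let $\sigma\neq 1$ be an automorphism with $f$ fixed points. Then $f\leq 10$. If $\sigma$ has order $3$ then $f\leq 9$, and if $\sigma$ has order $5$ then $f\leq 7$.
\end{prop}

\begin{proof}
Replacing $\sigma$ by a power, we may assume that it has prime order $p$. Let $\pi\colon C\rightarrow Y$ be the quotient map and $h$ the genus of $Y$. Then
\[ p(h-1)+\frac{(p-1)f}{2}+3=g+2\leq 2\gon(C)\leq p(h+3), \]
so $f\leq 8+\frac{2}{p-1}$. It remains to exclude $p=5$ and $f=8$, in which case $g=5h+12$ and $h\geq 2$.

Choose a non-invariant eigenfunction $y$ of $\sigma$ and write
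\[ \mathrm{div}(y)=\sum_{i=1}^8 a_iP_i+\pi^*\Delta, \]
where the $P_i$ are the fixed points and $a_i\in\{\pm1,\pm2\}$. Replacing $y$ by $y^2$ interchanges the indices with $|a_i|=1$ and those with $|a_i|=2$, so we may assume $\sum|a_i|\leq 12$. We may also change one $a_i$ by $\pm5$, at the cost of changing $\Delta$. In this way we can turn one absolute value from $2$ into $3$ or, if all are equal to $1$, from $1$ into $4$. We can therefore arrange that
\[ \sum|a_i|\leq 13 \quad\text{and}\quad \sum|a_i|\equiv h \pmod 2. \]
Then $\deg\Delta\equiv h\pmod 2$ and $|\deg\Delta|\leq 2\leq h$. The difference map from $\mathrm{Sym}^aY\times\mathrm{Sym}^bY$ to $\Pic^{a-b}(Y)$ is surjective when $a+b=h$. So $\Delta$ is linearly equivalent to a difference of effective divisors whose degrees add up to $h$. Multiplying $y$ by a function on $Y$, we obtain a non-constant function with at most $5h+13=g+1$ zeros and poles in total, a contradiction.
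\end{proof}

Next, we need a form of speciality that is inherited by covers.

\begin{defi}
A curve $D$ of genus $\gamma\geq 2$ is \emph{strongly special} if there are an integer $a\geq 2$ and a line bundle $L$ on $D$ such that
\[ h^0(D,L)\geq a \quad\text{and}\quad \deg L\leq\Big(1-\frac1a\Big)(\gamma-1). \]
\end{defi}

\begin{rmk}\label{covers}
By the Riemann-Hurwitz formula, a curve dominating a strongly special curve is strongly special. A strongly special curve is not Brill-Noether general, since $\rho(\gamma,a-1,\deg L)\leq 1-a^2$.
\end{rmk}

For the rest of this section $X$ is a curve of genus $h\geq 2$. A finite subgroup $S\subseteq\Pic^0(X)$ determines a connected \'etale abelian cover $X_S\rightarrow X$ of degree $|S|$. Any cover of $X$ on which the elements of $S$ become trivial factors through $X_S$.

\begin{prop}\label{cm}
Let $J\subseteq\Pic^0(X)$ be an abelian subvariety of dimension $n\geq 1$, with an action of the ring of integers $\OO$ of a CM field of degree $2n$. Then $X_S$ is strongly special for every finite $\OO$-submodule $S\subseteq J$ of sufficiently large order.
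\end{prop}

\begin{proof}
Let $B$ and $A$ be the duals of $J$ and $J/S$. We have a non-constant map $X\rightarrow B$, an isogeny $A\rightarrow B$ of degree $|S|$, and $X_S=X\times_BA$. We can write $B=\CC^n/\mathfrak{b}$ and $A=\CC^n/\mathfrak{a}$ for fractional ideals $\mathfrak{a}\subseteq\mathfrak{b}$, embedded by a CM type $(\varphi_1,\ldots,\varphi_n)$.

As the class number is finite, $\mathfrak{a}=\alpha\mathfrak{c}$ with $\mathfrak{c}$ in a fixed finite set of ideals. The product of the $|\varphi_i(\alpha)|^2$ is then comparable to $|S|$. By Dirichlet's unit theorem, after multiplying $\alpha$ by a unit we have
\[ |\varphi_i(\alpha)|^2\geq c\,|S|^{1/n}\quad\text{for all } i, \]
with $c>0$ independent of $S$. Fix a very ample line bundle on each $\CC^n/\mathfrak{c}$ and pull it back by the isomorphism $\alpha^{-1}\colon A\rightarrow\CC^n/\mathfrak{c}$. The Hermitian form of the resulting bundle is $O(|S|^{-1/n})$ times the standard form on $\CC^n$. The standard form descends to $B$, so its integral over $X_S$ is a constant times $|S|$. Our bundle thus has degree $O(|S|^{1-1/n})$ on $X_S$, and it has at least two sections there. The genus of $X_S$ is $|S|(h-1)+1$, so the conclusion follows with $a=2$.
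\end{proof}

\begin{prop}\label{weil}
Let $\ell$ be a prime not dividing $h-1$, and let $S$ be generated by two elements $\alpha,\beta\in\Pic^0(X)[\ell]$ with non-trivial Weil pairing. Then $X_S$ is strongly special.
\end{prop}

\begin{proof}
Let $\pi\colon Y\rightarrow X$ be the cyclic cover defined by $\alpha$, let $\sigma$ generate its Galois group and put $\eta=\pi^*\beta$. This bundle has order $\ell$ and trivial norm. By Tsen's theorem every function on $X$ is a norm, so $\eta$ is represented by a divisor with zero pushforward. Hence $\eta\cong\sigma^*M_0\otimes M_0^{-1}$ for some line bundle $M_0$.

We claim that $\ell$ does not divide $\deg M_0$; for $\ell=2$ compare \cite{Mumford}. Otherwise, after twisting by a pullback, $M_0$ has degree $0$ and is given by a unitary character of $H_1(Y,\ZZ)$. Choose a simple closed curve $b\subseteq X$ which is Poincar\'e dual to $\alpha$ modulo $\ell$. The cover $Y$ is obtained by cyclically glueing $\ell$ copies of $X$ cut along $b$, so the lifts of $b$ are homologous to each other. The character of $\sigma^*M_0\otimes M_0^{-1}$ is therefore trivial on them. But the character of $\eta$ takes there the value $\beta(b)$, which is different from $1$ by the assumption on the Weil pairing. This proves the claim.

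The integer $e=(\ell-1)(h-1)$ is prime to $\ell$. Twisting a power of $M_0$ by a pullback, we find a bundle $M$ of degree $e$ with $\sigma^*M\cong M\otimes\eta^j$ and $j$ prime to $\ell$. The curve $Y$ has genus $e+h$, so the locus of effective bundles in $\Pic^e(Y)$ has class $\theta^h/h!$. It meets the $h$-dimensional subvariety $M\otimes\pi^*\Pic^0(X)$, so we may take $M$ effective. Applying powers of $\sigma$, we see that all the $M\otimes\eta^i$ are effective. The pullback of $M$ to $X_S$ then has at least $\ell$ sections, and its degree is
\[ \ell e=\Big(1-\frac1\ell\Big)\ell^2(h-1). \]
This is the required inequality for $a=\ell$.
\end{proof}

\begin{prop}\label{surface}
Let $X$ be an ample curve on an abelian surface $B$, so that $J=\Pic^0(B)$ embeds in $\Pic^0(X)$. Let $H$ be a finite non-abelian group of automorphisms of the abelian surface $J$, acting on its tangent space as a subgroup of $\SL_2(\CC)$. Assume that $h=2$, or that $h=3$ and $H$ contains the quaternion group $Q_8$. Then $X_S$ is strongly special for every finite $H$-stable subgroup $S\subseteq J$ of sufficiently large order.
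\end{prop}

\begin{proof}
Write $B=\CC^2/\Lambda$ and view $S$ as a group of characters of $\Lambda$, with common kernel $\Lambda_S$. Then $X_S$ is the preimage of $X$ in $A=\CC^2/\Lambda_S$. Let $\gamma$ be its genus and let $\Omega$ be the alternating form on $\Lambda$ given by the class of $X$. We assume that $|S|$ is large and that $X_S$ is not strongly special.

We first show that, for every prime $\ell$, the group $S[\ell]$ contains no plane which is isotropic for the Weil pairing of $X$. Suppose that $\alpha,\beta$ span such a plane, and choose a basis $e_1,\ldots,e_4$ of $\Lambda/\ell\Lambda$ with $\alpha=e_1^*$ and $\beta=e_2^*$. The pairing is given by $\alpha\wedge\beta\wedge\Omega$, so $\Omega(e_3,e_4)=0$ modulo $\ell$. As $\Lambda_S$ maps into the span of $e_3$ and $e_4$, the form $\Omega$ is divisible by $\ell$ on $\Lambda_S$. Thus $X_S$ is numerically equivalent to $M^\ell$ for an ample bundle $M$ on $A$. For $j=\lfloor\ell/2\rfloor$, the sections of $M^j$ restrict injectively to $X_S$, and we have
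\[ h^0(A,M^j)=\frac{j^2}{\ell^2}(\gamma-1)\geq\frac{\gamma-1}{9},\qquad \deg M^j|_{X_S}=\frac{2j}{\ell}(\gamma-1)\leq\gamma-1. \]
Subtracting $a=\lfloor(\gamma-1)/18\rfloor$ points, we get a bundle of degree at most $\gamma-1-a$ with at least $a$ sections. Since $a^2\geq\gamma-1$ for large $\gamma$, this is a contradiction.

Together with Proposition \ref{weil} and Remark \ref{covers}, this shows that $S[\ell]$ is cyclic whenever $\ell$ does not divide $h-1$. Hence the part of $S$ of order prime to $h-1$ is cyclic, and the commutator subgroup of $H$ fixes it pointwise. A non-trivial element of $H$ has no eigenvalue $1$, so it fixes at most $16$ points of $J$. This settles the case $h=2$.

For $h=3$, it follows that $S$ contains an element whose order is a large power of $2$. Let $U$ be the $2$-adic Tate module of $J$. Through $Q_8$, the space $U\otimes\QQ$ is one-dimensional over the Hamilton quaternions over $\QQ_2$, which form a division algebra. So for every $v\in U\setminus 2U$, the submodule $\ZZ_2[Q_8]v$ has finite index in $U$. This index is locally constant in $v$, hence bounded by compactness. Therefore $S$ contains all of $J[2]$. But $J[2]$ contains an isotropic plane, again a contradiction.
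\end{proof}

\section{Linear groups acting on curves}

Let a finite group $H$ act faithfully on a curve $X$ of genus $h\geq 2$, with $|H|>6(h-1)$. By the Riemann-Hurwitz formula the quotient is $\pone$, and the orders $m_1\leq\cdots\leq m_s$ of the non-trivial stabilizers, one for each branch point, satisfy
\[ 0<s-2-\sum_{i=1}^s\frac1{m_i}=\frac{2h-2}{|H|}<\frac13. \]
The signature $(m_1,\ldots,m_s)$ is therefore of one of the forms
\begin{equation}\label{list}
\begin{gathered}
(2,2,2,m)\ \text{with}\ 3\leq m\leq 5,\qquad (2,k,m)\ \text{with}\ 3\leq k\leq 11,\\
(3,3,m),\quad (3,4,m),\quad (3,5,5),\quad (3,5,6),\quad (3,5,7),\quad (4,4,4),\quad (4,4,5).
\end{gathered}
\end{equation}
The group $H$ has generators $x_1,\ldots,x_s$ of orders $m_1,\ldots,m_s$ with product $1$, and the elements having a fixed point are the conjugates of their powers. If $w\neq 1$ is a power of $x_i$ with $f$ fixed points, then the normalizer of $\langle w\rangle$ permutes these points, so
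\begin{equation}\label{normalizer}
|N_H(\langle w\rangle)|\leq m_if.
\end{equation}

We denote by $Q_{4k}$, $2T$, $2O$ and $2I$ the binary dihedral, tetrahedral, octahedral and icosahedral groups, of orders $4k$, $24$, $48$ and $120$.

\begin{prop}\label{linear}
In the situation above, assume that $H$ is an irreducible subgroup of $\GL_n(\CC)$ and that
\begin{enumerate}
\item no non-trivial power of any $x_i$ has $1$ as an eigenvalue,
\item the non-trivial elements of $H$ satisfy on $X$ the bounds of Proposition \ref{fixed}.
\end{enumerate}
Then $s=3$. Moreover, either $n=1$, or $H\subseteq\SL_2(\CC)$ appears in the following table, where $f$ is the number of fixed points of $-1$.
\[
\begin{array}{c|cccccc}
\text{signature} & (4,4,4) & (3,4,4) & (3,3,4) & (3,3,6) & (3,4,6) & (4,4,5)\\ \hline
H & Q_8 & Q_{12} & 2T & 2T & 2T & Q_{20}\\
h & 2&2&2&3&4&4\\
f & 6&6&6&4&10&10
\end{array}
\]
\end{prop}

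\begin{proof}
The eigenvalues of $x_i$ are primitive $m_i$-th roots of unity. In particular $x_i=-1$ if $m_i=2$. This excludes $(2,2,2,m)$, and shows that $H$ is abelian, so $n=1$, for the signatures $(2,k,m)$. From now on $s=3$, $m_1\geq 3$ and $n\geq 2$. Any two of the $x_i$ generate $H$, so none of them is scalar. We distinguish two cases.

\medskip
1. \emph{Two of the $m_i$ belong to $\{3,4,6\}$.} The corresponding generators satisfy quadratic equations with distinct roots. Subtracting scalars from them, we obtain matrices $u$ and $v$ whose squares are non-zero scalars. If $\xi$ is an eigenvector of $uv$, then $\xi$ and $v\xi$ span an invariant subspace, so $n=2$. The two generators then have determinant $1$. Thus $H$ is a non-abelian subgroup of $\SL_2(\CC)$, its only involution is $-1$, and
\[ f=\sum_{m_i\ \mathrm{even}}\frac{|H|}{m_i}\leq 10. \]

$\bullet$ If $H$ is binary dihedral, two of the generators lie outside a cyclic subgroup of index $2$ and have order $4$. This gives the three columns with $H=Q_{4k}$.

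$\bullet$ If $H=2T$, the $m_i$ belong to $\{3,4,6\}$. At most one of them is $4$, since the elements of order $4$ lie in $Q_8$. This gives the other three columns.

$\bullet$ If $H=2O$, two generators map to odd permutations in $S_4$. They have order $4$ or $8$, so $f\geq 12$.

$\bullet$ If $H=2I$, an even $m_i$ is at most $10$ and gives $f\geq 12$. So the signature is $(3,3,5)$. An element of order $3$ in $\mathrm{SU}(2)$ is a quaternion $-\frac12+\frac{\sqrt3}{2}q$, with $q$ imaginary of norm $1$. The product of two such elements has trace at least $-1$. However, in a Galois conjugate of our representation $x_3$ has trace $2\cos(4\pi/5)<-1$.

\medskip
2. \emph{The signature is $(3,5,m)$ with $m=5$ or $m=7$.} We show that this is impossible. Write $x,y,z$ for the generators. The abelianization of $H$ is trivial if $m=7$ and has order dividing $5$ if $m=5$. In both cases $x$ lies in the commutator subgroup $H'$. By \eqref{normalizer}, we have $|N_H(\langle x\rangle)|\leq 27$ and $|N_H(\langle y\rangle)|\leq 35$. The orthogonality relations for the columns of $x$ and $x^{-1}$ give
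\begin{equation}\label{orth}
\sum_\psi\big(\re\psi(x)\big)^2=\frac{|N_H(\langle x\rangle)|}{2}\leq\frac{27}{2},
\end{equation}
where $\psi$ runs over the irreducible characters.

Let $\chi$ be the character of $H\subseteq\GL_n(\CC)$ and let $k$ be the number of its Galois conjugates. Each conjugate has real part $-n/2$ at $x$, so $kn^2\leq 50$. The sum of the conjugates is a rational character for which $y$ and $z$ have no eigenvalue $1$. Hence $kn$ is divisible by $4$ and by $m-1$. Also $n\neq 3$, because $x$ is non-scalar of determinant $1$. It follows that $n=2$, or that $n=4$ and $k\leq 3$. In the latter case $\chi(x)=-2$.

$\bullet$ Let $n=2$. The image of $H$ in $\mathrm{PGL}_2(\CC)$ is not cyclic and is generated by elements of orders $3$ and $5$, so it is $A_5$. Then $m=5$, and $H$ is generated by $H'=2I$ and scalars. If $H\neq H'$, the centralizer of $y$ has order $50$, which is too large. If $H=2I$, the groups $\langle y\rangle$ and $\langle z\rangle$ are conjugate and have normalizers of order $20$. So $y$ has $4+4=8$ fixed points, which is too many.

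$\bullet$ Let $n=4$ and $m=7$. Then $k=3$, and the trivial character together with the conjugates of $\chi$ contributes $13$ to \eqref{orth}. Since $2\re\psi(x)$ is an integer, every non-trivial $\psi$ has $\re\psi(x)\leq\frac12$. It also has degree at least $2$, because $H$ is perfect. The character $\bigwedge^2\chi$ has degree $6$ and contains the trivial character at most once, so its value at $x$ is at most $2$. But this value is $\frac12(\chi(x)^2-\chi(x^2))=3$.

$\bullet$ Let $n=4$ and $m=5$. The group $H$ is perfect, for otherwise the five twists of $\chi$ by linear characters, which have distinct determinants, would contribute $20$ to \eqref{orth}. Let $P$ be a Sylow $5$-subgroup containing $y$. It is abelian, as $n<5$, so $|P|\leq 35$. Since $k\leq 3$, the values of $\chi$ on $P$ lie in $\QQ(\sqrt5)$, and
\[ \chi|_P=\alpha+\alpha^{-1}+\beta+\beta^{-1} \]
for characters $\alpha,\beta$ generating the dual of $P$. Because $H$ is perfect, the transfer shows that $W=N_H(P)/C_H(P)$ fixes no non-trivial element of $P$.

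It follows that $W$ contains the inversion of $P$. Indeed, if $P$ is cyclic, then $W$ is a non-trivial subgroup of $\ZZ/4$. If not, $W$ is contained in the dihedral group of order $8$ preserving $\{\alpha^{\pm1},\beta^{\pm1}\}$, in which a subgroup not containing the inversion is trivial or generated by a reflection. We deduce that $2|P|$ divides $|N_H(\langle y\rangle)|$, so $|P|=5$. Then $\langle y\rangle$ and $\langle z\rangle$ are conjugate, and $y$ has $\frac25|N_H(\langle y\rangle)|\leq 7$ fixed points. Thus $N_H(\langle y\rangle)$ is dihedral of order $10$.

Consequently all characters are real at $y$, we have $\sum_\psi\psi(y)^2=5$, and $y$ is not conjugate to $y^2$. The value $\chi(y)$ is $-1$ or $-1\pm\sqrt5$, and the second option would contribute $12$ together with its conjugate. So $\chi(y)=-1$. Some character $\psi$ is irrational at $y$. Let $\psi'$ be its image under a Galois automorphism which fixes the cube roots of unity and moves $\sqrt5$. Then $\psi(y)^2+\psi'(y)^2\geq 3$, with equality only if $\psi(y)+\psi'(y)=\pm1$. So equality holds, and all characters other than $1,\chi,\psi,\psi'$ vanish at $y$. Orthogonality of the columns of $y$ and $1$ gives $\psi(1)=3$ and $\psi(y)+\psi'(y)=1$. Orthogonality of the columns of $y$ and $x$ then gives $1+2+\psi(x)=0$. This is absurd, as $-3$ is not a sum of three cube roots of unity.
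\end{proof}

\section{The automorphisms of Brill-Noether general curves}

We will use the following result, which combines theorems of Fong \cite{Fong}, Hartley-Meixner \cite{HM} and Khukhro, see \cite[Corollary 5.4.1]{Khukhro}.

\begin{trm}\label{nilpotent}
If a finite group has an automorphism of prime order $p$ with exactly $q$ fixed points, then it has a nilpotent subgroup whose class is bounded in terms of $p$ and whose index is bounded in terms of $p$ and $q$.
\end{trm}

\textbf{Proof of Theorem \ref{bound}:} Suppose that there is a sequence of Brill-Noether general curves $C$ of genus $g\rightarrow\infty$ for which $G=\Aut(C)$ has order greater than $6(g-1)$. The word ``bounded'' refers to this sequence, and we pass to subsequences freely. The signature of $G$ appears in \eqref{list}, and we choose generators $x_1,\ldots,x_s$ accordingly.

As $m_1\leq 4$, Proposition \ref{fixed} and \eqref{normalizer} provide an element of order $2$ or $3$ whose centralizer has order at most $40$. We apply Theorem \ref{nilpotent} to conjugation by this element and take the normal core of the resulting subgroup. This gives a normal nilpotent subgroup $N\subseteq G$ of bounded index and bounded class. It has a bounded number of generators, since $G$ does. The order of such a group is bounded in terms of the order of its center, and also in terms of the order of its abelianization. Both of these orders therefore tend to infinity.

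\medskip
1. \emph{The group $N$ acts freely.} Suppose that $w\in N\setminus\{1\}$ fixes a point $P$. The center of $N$ permutes the at most $10$ fixed points of $w$, so some non-trivial central element fixes $P$. This element fixes the whole $N$-orbit of $P$, which must then have at most $10$ points. Hence the stabilizer of $P$ has bounded index in $G$. It follows that $s=3$, that $m_3\rightarrow\infty$, and that $\langle x_3\rangle$ contains a subgroup $Z$ which is normal and of bounded index in $G$.

The non-trivial powers of $x_1$ and $x_2$ have bounded centralizers, so they act non-trivially on $Z$. Since $x_1x_2$ acts trivially, we get $m_1=m_2$, and the signature is $(3,3,m_3)$. The centralizer $G_0$ of $Z$ then has index $3$. The triple cover $C/G_0\rightarrow C/G$ has two branch points, so $C/G_0\cong\pone$, and $C\rightarrow C/G_0$ has three branch points. As $Z$ is central in $G_0$, the transfer $G_0\rightarrow Z$ is the map $w\mapsto w^{[G_0:Z]}$, and its image is cyclic of order $q\rightarrow\infty$. Thus $C\rightarrow C/G_0$ factors through a cyclic cover $D$ of degree $q$, with equation
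\[ y^q=t^a(t-1)^b. \]
Let $k$ be the largest integer with $k^2<q$. By Dirichlet's approximation theorem there are integers $j,u,v$ with $1\leq j\leq k^2$ and
\[ \Big|\frac{ja}{q}-u\Big|\leq\frac1k,\qquad \Big|\frac{jb}{q}-v\Big|\leq\frac1k. \]
The function $y^jt^{-u}(t-1)^{-v}$ is not Galois invariant, hence not constant, and it has degree at most $2q/k$ on $D$. By the Hurwitz bound, $\gon(C)\leq 2|G_0|/k=o(g)$. This is a contradiction.

\medskip
2. \emph{Reduction to a linear group.} We may now assume that the group $H_0=G/N$, the signature and the genus of $X_0=C/N$ are constant. The characters of $N$ form an $H_0$-stable subgroup $S_0\subseteq\Pic^0(X_0)$, which becomes trivial on $C$ and whose order tends to infinity. Let $w$ be a non-trivial power of some $x_i$. There are $[N:C_N(w)]$ distinct commutators of $w$ with elements of $N$, and a $w$-invariant character kills them all. Hence the group $S_0^w$ of invariants satisfies
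\begin{equation}\label{invariants}
|S_0^w|\leq|C_N(w)|\leq 10m_i.
\end{equation}

For a primitive central idempotent $e$ of $\QQ[H_0]$, put $\tilde e=|H_0|e\in\ZZ[H_0]$. The elements $\tilde e$ add up to $|H_0|$, and multiplication by a fixed positive integer has bounded kernel on $\Pic^0(X_0)$. We can therefore choose $e$ such that $|\tilde eS_0|\rightarrow\infty$. Let $\tau\colon H_0\rightarrow\GL_n(\CC)$ be an irreducible representation belonging to $e$.

We claim that $\tau(w)$ does not have the eigenvalue $1$. Otherwise, the sum $\nu$ of the elements of $\langle w\rangle$ has non-zero image in the simple algebra $\QQ[H_0]e$. A positive multiple of $\tilde e$ is then a fixed sum of elements $u\nu v$ with $u,v\in\ZZ[H_0]$. Since $\nu S_0\subseteq S_0^w$, the estimate \eqref{invariants} would bound $|\tilde eS_0|$. This proves the claim.

Let $H$ be the image of $\tau$, let $K$ be the kernel of $G\rightarrow H$ and put $X=C/K$. By the claim, the stabilizers in $G$ inject into $H$. So $K$ acts freely, and $H$ acts on $X$ with the same signature as $G$. The number of fixed points of an element of $H$ is the average of the numbers of fixed points of its lifts to $G$, and a lift having a fixed point has the same order as the element. Both hypotheses of Proposition \ref{linear} are thus satisfied. In particular $s=3$, and we may assume that $X$ and the action of $H$ are constant.

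Let $J=\tilde e\Pic^0(X)$. As $e$ is invariant under the kernel of $\tau$, pullback gives an isogeny $J\rightarrow\tilde e\Pic^0(X_0)$. The preimage $S$ of $\tilde eS_0$ is $H$-stable, its order tends to infinity, and $C$ dominates $X_S$. By Remark \ref{covers}, the curve $X_S$ is not strongly special. Finally, by the equivariant Riemann-Hurwitz formula, $\tau$ and each of its Galois conjugates occur in $H^1(X,\CC)$ with multiplicity
\[ -2n+\sum_{i=1}^3\mathrm{rank}\big(\tau(x_i)-1\big)=n. \]

\medskip
3. \emph{The cases of Proposition \ref{linear}.} We obtain a contradiction in each of them.

$\bullet$ Let $n=1$, so that $H$ is cyclic of some order $m\geq 3$. Then $J$ has dimension $\varphi(m)/2$ and $\ZZ[H]$ acts on it through $\ZZ[e^{2\pi i/m}]$. This contradicts Proposition \ref{cm}.

$\bullet$ Let $n=2$ and $h=2$. Then $H^1(X,\CC)$ consists of two copies of $\tau$, so $J=\Pic^0(X)$, and $H$ acts on its tangent space by $\tau$. This contradicts Proposition \ref{surface}, applied to the embedding of $X$ in its Jacobian.

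$\bullet$ Let $n=2$ and $h=3$. The involution $-1$ has $4$ fixed points, so its quotient is elliptic. The anti-invariant part of $H^1(X,\CC)$ consists of two copies of $\tau$, and $J$ is the Prym variety of this double cover. By \cite[Section 1]{Barth}, a bielliptic curve of genus $3$ embeds in the dual of its Prym variety, by the map induced from the Abel-Jacobi map. Since $2T$ contains $Q_8$, we again contradict Proposition \ref{surface}.

$\bullet$ Let $n=2$ and $h=4$. One of the generators $x\in G$ has order $4$, and $t=x^2$ lifts $-1$. The elements of the coset $tK$ have $10$ fixed points on average, and none has more. Hence they all have exactly $10$, and they are all involutions. It follows that conjugation by $t$ inverts every element of $K$. If $\gamma$ is the genus of $C/\langle t\rangle$, we have
\[ 3|K|+1=g=2\gamma+4, \]
so $|K|$ is odd. All orbits of $\langle x\rangle$ on $K\setminus\{1\}$ then have length $4$. Thus $|K|\equiv 1\pmod 4$ and $\gamma$ is even. The curve $C/\langle t\rangle$ has a pencil of degree $\gamma/2+1$, and therefore $\gon(C)\leq\gamma+2=g/2$. This last contradiction completes the proof. \hfill $\square$

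\end{document}
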